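# The number of convex lattice polygons of given area

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(A)$ be the number of convex lattice polygons of area $A$, up to affine automorphisms of $\mathbb Z^2$. Arnold and Bárány–Pach proved that $\log N(A)\asymp A^{1/3}$. Bárány asked whether $A^{-1/3}\log N(A)$ converges, and to what limit. We prove that
$$\log N(A)=cA^{1/3}+O(\log A),$$
where $c=7.30\ldots$ is given by an explicit maximization in one variable. The constant is strictly larger than the value $3(12\zeta(3))^{1/3}$ suggested by ellipses, because the Riemann zeta function has nontrivial zeros. We also determine the three related limits asked for by Liu and Zong, and show that a typical polygon has lattice width of order $A^{1/3}$.

## 1. Introduction

A *polygon* is a two-dimensional convex hull of finitely many points of $\mathbb Z^2$. Two polygons are in the same *class* if an affine automorphism of $\mathbb Z^2$ maps one to the other.

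### Previous results

Let $v(m)$ be the number of classes of area $m/2$. Arnold [1] proved $m^{1/3}\ll\log v(m)\ll m^{1/3}\log m$, and Bárány and Pach [4] removed the logarithm. The order of magnitude is also known in higher dimensions [3, 6, 7]. Liu and Zong [15] obtained the same order for centrally symmetric polygons, and for polygons with a given number of lattice points. To my knowledge these are the best previous results.

In 2008 Bárány asked whether $\lim m^{-1/3}\log v(m)$ exists, and what its value is (see [15, Remark 2]). Liu and Zong asked the same for their three variants [15, Remark 2 and Problem 1].

More is known when the area constraint is replaced by a container, starting with the work of Bárány, Sinai and Vershik [2, 17, 18]; see also [8, 10]. By [2, Theorem 3.1], a disc of area $A$ contains $\exp((c_0+o(1))A^{1/3})$ polygons, where
$$c_0=3(12\zeta(3))^{1/3}=7.3028\ldots.$$
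By the affine isoperimetric inequality, no other fixed shape does better. Thus $c_0$ is the natural guess for Arnold's problem. We show that it is slightly too small.

### New results

Let $\varphi$ be Euler's function, let $f(x)=-\log(1-e^{-x})$, and put
$$F(t)=\sum_{q\ge1}\varphi(q)f(qt)\qquad(t>0).$$
This is a decreasing bijection of $(0,\infty)$. Let $Y$ be its inverse, and define
$$\Psi(\lambda)=\frac12\int_0^\lambda\frac{Y(u)}{\sqrt{\lambda-u}}\,du,\qquad \Psi_*=\sup_{\lambda>0}\Psi(\lambda),\qquad c=6\,\Psi_*^{2/3}.$$

Fix one of three notions of *size*: area, number of lattice points, or number of interior lattice points. Let $N(n)$ be the number of classes of size exactly $n$. Here $n\in\frac12\mathbb Z$ for area and $n\in\mathbb Z$ otherwise.

Let $N^{\rm s}(n)$ count those classes that are symmetric about a lattice point. For such polygons the area is an integer and the other two sizes are odd, and we restrict $n$ accordingly.

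**Theorem 1.** *For each of the three sizes, as $n\to\infty$,*
$$\log N(n)=c\,n^{1/3}+O(\log n),\qquad \log N^{\rm s}(n)=\tfrac c2\,n^{1/3}+O(\log n).$$

**Theorem 2.** *The supremum $\Psi_*$ is attained, and $c_0<c\le(1.00019)^{2/3}c_0$. In particular,*
$$\lim_{m\to\infty} m^{-1/3}\log v(m)=2^{-1/3}c=5.796\ldots.$$

The *lattice width* of $P$ is the minimum of $\max_P\ell-\min_P\ell$ over nonzero integer linear forms $\ell$. A polygon of area $A$ can have lattice width of order $A^{1/2}$, but typical ones are much thinner.

**Theorem 3.** *There are constants $\alpha_1,\alpha_2,\delta>0$ such that, for large $n$, all but a fraction $e^{-\delta n^{1/3}}$ of the classes of size $n$ have lattice width in $[\alpha_1n^{1/3},\alpha_2n^{1/3}]$.*

All results are unconditional. We do not claim that the maximizer of $\Psi$ is unique.

### Method

We use the Khintchine–Meinardus method, as developed by Granovsky and Stark [13]. One writes a count as an exponential factor, times a partition function, times a local probability for a sum of independent variables. One then studies the partition function through the poles of its Dirichlet series.

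Their theorem does not apply directly, for two reasons. Area is quadratic rather than additive in the edges. Also, our Dirichlet series $\zeta(s+1)\zeta(s-1)/\zeta(s)$ has non-real poles. We deal with the first point by letting Khintchine's parameter depend on the slope of the edge. The second point is the source of the inequality $c>c_0$.

Independent edge multiplicities were introduced by Sinai [17]. The function $F$ and the zeros of $\zeta$ appear in [9, 10], where the zeros affect only lower-order terms. An elongation like that in Theorem 3 was found by Bárány and Tokushige [5] for lattice $n$-gons of minimum area.

## 2. Preliminaries

Put $\kappa=\zeta(3)/\zeta(2)=0.73076\ldots$ and $x_+=\max(x,0)$. Write
$$F(t)=\sum_{k\ge1}\Lambda_ke^{-kt},\qquad \Lambda_k=\frac1k\sum_{q\mid k}q\varphi(q),\qquad e^{F(t)}=\sum_{j\ge0}d_je^{-jt}.$$
The $d_j$ are nonnegative, and $d_0=d_1=1$. The function $F$ is convex and $-F'\ge F$. Hence $Y$ is convex and decreasing, and
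$$|uY'(u)|\le1.\tag{1}$$

From $\varphi(q)=\sum_{mk=q}\mu(m)k$ we get
$$F(t)=\sum_{m,j\ge1}\frac{\mu(m)}{4j\sinh^2(mjt/2)}.$$
So $t^2F(t)$ is bounded and tends to $\kappa$ as $t\to0$. Consequently $\sqrt u\,Y(u)$ is bounded and tends to $\sqrt\kappa$ as $u\to\infty$. It tends to $0$ as $u\to0$, since $F$ decays exponentially.

A substitution and Fubini's theorem give
$$\frac{\Psi(\lambda)}{\sqrt\lambda}=\int_0^1Y(\lambda(1-x^2))\,dx=t+\int_t^\infty\Big(1-\sqrt{1-F(y)/\lambda}\Big)dy,\qquad t=Y(\lambda).\tag{2}$$
By dominated convergence, $\Psi$ is continuous, $\Psi(0+)=0$, and
$$\Psi_\infty:=\lim_{\lambda\to\infty}\Psi(\lambda)=\tfrac\pi2\sqrt\kappa.$$
Note that $6\Psi_\infty^{2/3}=c_0$.

**Fractions.** Let $q(r)$ be the denominator of $r\in\mathbb Q$ in lowest terms. Since $q$ has at most $2\sqrt q$ divisors, Möbius inversion gives, for every bounded interval $I$,
$$\big|\#\{r\in I:q(r)=q\}-\varphi(q)|I|\big|\le2\sqrt q.\tag{3}$$
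Integrating over level sets, we obtain for every bounded, integrable, unimodal $\psi\ge0$ that
$$\Big|\sum_{q(r)=q}\psi(r)-\varphi(q)\int_{\mathbb R}\psi\Big|\le2\sqrt q\,\sup\psi.\tag{4}$$

**Chains.** A *chain* is a nonzero, finitely supported function $\omega:\mathbb Q\to\mathbb Z_{\ge0}$. It encodes the convex polygonal line whose edges are the vectors $\omega(r)q(r)(1,r)$, in increasing order of the slope $r$. Its *width* and *height* are
$$W=\sum_r\omega(r)q(r),\qquad H=\sum_r\omega(r)q(r)r.$$
Put $X(u)=\sum_{r<u}\omega(r)q(r)$. The area between the chain and its chord is
$$a(\omega)=\frac12\sum_{r<r'}\omega(r)q(r)\,\omega(r')q(r')\,(r'-r)=\frac12\int_{\mathbb R}X(u)(W-X(u))\,du.\tag{5}$$
An integer shear adds an integer to all slopes and preserves $W$ and $a$. A chain is *normalized* if its least slope lies in $[0,1)$.

## 3. The zeros of $\zeta$ force $\Psi_*>\Psi_\infty$

For $\Re s>2$, termwise integration gives
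$$M(s):=\int_0^\infty F(t)t^{s-1}dt=\Gamma(s)\frac{\zeta(s+1)\zeta(s-1)}{\zeta(s)}.$$
Let $E(t)=\int_0^\infty F(t\sqrt{1+u^2})\,du$. Its Mellin transform is
$$\widehat E(s)=M(s)\,\frac{\sqrt\pi\,\Gamma((s-1)/2)}{2\,\Gamma(s/2)}.$$
The only pole of $\widehat E$ on the positive real axis is the simple pole at $s=2$, with residue $\pi\kappa/2$. Indeed, $M(1)=0$ and $\zeta$ has no positive real zeros. On the other hand, every nontrivial zero $\rho$ of $\zeta$ is a pole of $\widehat E$, since $\zeta(\rho\pm1)\ne0$.

Suppose that $E(t)\le\pi\kappa/(2t^2)$ for all $t\in(0,1]$. For $\Re s>2$,
$$\int_0^1\Big(\frac{\pi\kappa}{2t^2}-E(t)\Big)t^{s-1}dt=\frac{\pi\kappa}{2(s-2)}-\widehat E(s)+\int_1^\infty E(t)t^{s-1}dt.$$
The last integral is entire, so the right side is regular on the positive real axis. By Landau's theorem [16, §15.1], such a transform of a nonnegative function is singular at the real point of its abscissa of convergence. The left side therefore converges, and is holomorphic, for $\Re s>0$. This contradicts the poles at the zeros $\rho$.

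So we may fix $t$ with $t^2E(t)>\pi\kappa/2$. Put $\lambda=F(t)$ and $p(y)=\sqrt{1-t^2/y^2}$. For $y>t$, the AM–GM inequality gives
$$\sqrt{\lambda-F(y)}\le\frac{\lambda-F(y)}{2p\sqrt\lambda}+\frac{p\sqrt\lambda}2.$$
We have $\int_t^\infty\frac{(1-p)^2}{2p}dy=(1-\frac\pi4)t$ and $\int_t^\infty\frac Fp\,dy=tE(t)$. Hence (2) yields
$$\Psi(\lambda)\ge\frac{\pi t\sqrt\lambda}4+\frac{tE(t)}{2\sqrt\lambda}\ge\sqrt{\frac{\pi t^2E(t)}2}>\Psi_\infty.$$
Thus $c>c_0$. Since $\Psi$ is continuous with limits $0$ and $\Psi_\infty$ at the two ends, its supremum is attained.

## 4. The upper bound

Let $A\ge2$, $1\le W\le A$ and $\beta>0$. Define
$$Z=\sum_\omega e^{-\beta a(\omega)},$$
summed over normalized chains of width $W$ with $a(\omega)\le A$. Put
$$V(x)=\tfrac12\beta x(W-x),\qquad\lambda=\max V=\beta W^2/8.$$
By (5), $\beta a(\omega)=\int V(X(u))\,du$. The function $Y\circ V$ is positive and convex on $(0,W)$, so (2) gives
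$$\sum_{i=1}^{W-1}Y(V(i))\le\int_0^WY(V(x))\,dx=\sqrt{8/\beta}\;\Psi(\lambda).\tag{6}$$
If $W=1$ then $Z=1$, so we assume $W\ge2$ in the next two proofs.

**Proposition 4.** *Fix $\lambda_1>0$. If $\lambda\le\lambda_1$, then*
$$\log Z\le\sqrt{8/\beta}\;\Psi(\lambda)+O_{\lambda_1}(\log A).$$

*Proof.* Follow the nondecreasing sequence $X(1),X(2),\ldots$ until it reaches $W$. We have $X(0)=0<X(1)$. There are $d_j$ ways to choose $\omega$ on $[k,k+1)$ with total width $j$. If $X(k)=i$ and $X(k+1)=i+j$, then by concavity
$$\int_k^{k+1}V(X(u))\,du\ge\min(V(i),V(i+j)).$$
Summing the geometric series that comes from the steps with $j=0$, we get $Z\le\sum_{i=1}^Wd_iB_i$, where $B_W=1$ and
$$B_i=\frac1{e^{V(i)}-1}\sum_{j=1}^{W-i}d_j\,e^{(V(i)-V(i+j))_+}B_{i+j}\qquad(1\le i<W).$$

Put $y_i=Y(V(i))$, so that $y_i\ge t_0:=Y(\lambda_1)$. Let $\widetilde B_i=B_i\exp(-\sum_{l=i}^{W-1}y_l)$. Then
$$\widetilde B_i=\frac1{e^{V(i)}-1}\sum_{j=1}^{W-i}d_je^{-jy_i+z_j}\widetilde B_{i+j},\qquad z_j=(V(i)-V(i+j))_++\sum_{l=i}^{i+j-1}(y_i-y_l).$$
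For $l\ge i$ we have $V(l)\le(l/i)V(i)$, so (1) gives $y_i-y_l\le\log(l/i)$. Also $|V'|\le4\lambda_1/W$ on $[0,W]$. Therefore
$$z_j\le(4\lambda_1+1)j^2/i,\qquad e^{-jy_i+z_j}\le e^{\lambda_1-y_i-(j-1)t_0}.$$

By the definition of $y_i$,
$$\sum_{j\ge1}d_je^{-jy_i}=e^{V(i)}-1\ge e^{-y_i}.$$
Using $e^z\le1+z_+e^z$ and $\sum_j j^2d_je^{-jt_0}<\infty$, we conclude that
$$\frac1{e^{V(i)}-1}\sum_{j=1}^{W-i}d_je^{-jy_i+z_j}\le1+\frac Ci,\qquad C=C(\lambda_1).$$
By downward induction, $\widetilde B_i\le\prod_{l=i}^{W-1}(1+C/l)\le(eW)^C$. Thus
$$Z\le(eW)^C\exp\Big(\sum_{l=1}^{W-1}y_l\Big)\sum_{i\ge1}d_ie^{-(i-1)t_0},$$
and (6) finishes the proof. ∎

**Proposition 5.** *Fix $\varepsilon\in(0,1)$. If $\lambda\ge1$, then*
$$\log Z\le\sqrt{8/\beta}\;e^{\varepsilon/2}\Psi(e^{-\varepsilon}\lambda)+O_\varepsilon\big((\lambda^{3/4}+\log A)\log A\big).$$

*Proof.* Let $\sigma_i$ be the slope of the chain over $[i-1,i]$. By (5),
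$$\beta a(\omega)=\sum_{i=1}^{W-1}V(i)(\sigma_{i+1}-\sigma_i).$$
In particular, all slopes lie in $[0,2A+1]$.

Split $\{1,\dots,W-1\}$ into maximal intervals $[i_k,i_{k+1})$ on which $\lfloor\varepsilon^{-1}\log V(i)\rfloor$ is constant, where $1=i_0<\dots<i_R=W$. Since $V$ is unimodal and these values of $V$ differ by a factor at most $W$, we have $R\ll_\varepsilon\log A$. Let $V_k$ be the least value of $V(i)$ on the $k$th interval, and put $t_k=Y(V_k)$. Then $t_k\ge Y(\lambda)\gg\lambda^{-1/2}$.

Fix the slopes $\sigma_{i_k}$ and their multiplicities for $0\le k\le R$. There are $A^{O(R)}$ choices. Let $I_k=(\sigma_{i_k},\sigma_{i_{k+1}})$. Then
$$\beta a(\omega)\ge\sum_kV_k|I_k|.$$
The restriction of $\omega$ to $I_k$ has width at most $i_{k+1}-i_k$. So the number of possible restrictions is at most
$$\exp\Big(t_k(i_{k+1}-i_k)+\sum_{r\in I_k}f(q(r)t_k)\Big).$$
Expanding $f$ shows that $\sum_q\sqrt q\,f(qt)\ll t^{-3/2}$ for all $t>0$. By (3), the sum over $I_k$ is therefore $V_k|I_k|+O(\lambda^{3/4})$.

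The terms $V_k|I_k|$ cancel against the weight $e^{-\beta a(\omega)}$. Finally,
$$\sum_kt_k(i_{k+1}-i_k)\le\sum_{i=1}^{W-1}Y(e^{-\varepsilon}V(i)),$$
and we apply (6) with $e^{-\varepsilon}\beta$ in place of $\beta$. ∎

### From chains to polygons

Represent a class of size $n\ge1$ by a polygon $P$ whose horizontal width $W$ equals its lattice width. Its boundary consists of a lower chain $\omega_1$, an upper chain $\omega_2$ rotated by $180^\circ$, and vertical edges of lengths $b_1,b_2\ge0$. Thus
$$\operatorname{area}P=a(\omega_1)+a(\omega_2)+W(b_1+b_2)/2.$$
The numbers $b_1,b_2$ and the normalizations of the two chains determine the class. Indeed, $b_2-b_1$ fixes the difference of the heights, and hence the relative shear.

For each of the three sizes,
$$a(\omega_1)+a(\omega_2)\le n+W,\qquad\operatorname{area}P\le2(n+W).\tag{7}$$
For the first two sizes this holds because $\operatorname{area}P\le n$, using Pick's formula for the second. If $n$ counts interior points, then $W\ge2$ and there are at most $2W+b_1+b_2$ boundary points. Pick's formula then gives
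$$a(\omega_1)+a(\omega_2)+(W-1)(b_1+b_2)/2\le n+W,$$
which implies (7).

A planar convex body of lattice width $W$ has area at least $3W^2/8$ [12]. Hence $W\ll\sqrt n$ and $b_1,b_2\ll n$, and we may take $A=O(n)$ in the definition of $Z$.

Choose $\beta=2(\Psi_*/n)^{2/3}$. Then
$$\beta n=\tfrac c3n^{1/3},\qquad\sqrt{8/\beta}\;\Psi_*=\tfrac c3n^{1/3},\qquad\beta W\ll1,\qquad\lambda\ll n^{1/3}.$$
By (7), the number $N_W(n)$ of classes of size $n$ and lattice width $W$ satisfies
$$N_W(n)\ll n^2e^{\beta n}Z^2.$$

Since $\Psi_\infty<\Psi_*$, we can fix $\varepsilon$, $\lambda_1\ge1$ and $\theta<1$ such that $e^{\varepsilon/2}\Psi(e^{-\varepsilon}\lambda)\le\theta\Psi_*$ for all $\lambda\ge\lambda_1$. Propositions 4 and 5 give, uniformly in $W$,
$$\log N_W(n)\le\begin{cases}\frac c3\big(1+2\Psi(\lambda)/\Psi_*\big)n^{1/3}+O(\log n),&\lambda\le\lambda_1,\\[3pt] \frac c3(1+2\theta)\,n^{1/3}+O(n^{1/4}\log n),&\lambda>\lambda_1.\end{cases}\tag{8}$$
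Summing over $W$ proves the upper bound for $N(n)$.

A symmetric polygon has $\omega_1=\omega_2$ and $b_1=b_2$. So the symmetric classes of lattice width $W$ number $O(ne^{\beta n/2}Z)$, which proves the upper bound for $N^{\rm s}(n)$.

## 5. The lower bound

In this section $\lambda$ is a fixed maximizer of $\Psi$, and implied constants may depend on it. Put
$$t=Y(\lambda),\qquad J=\Psi_*/\sqrt\lambda,\qquad p(y)=\sqrt{1-F(y)/\lambda}\quad(y\ge t).$$

### An additive energy that controls area

By (1), we may differentiate the first integral in (2) under the integral sign. The equation $\Psi'(\lambda)=0$ and the substitution $x=p(y)$ give
$$J=-2\int_0^1\lambda(1-x^2)\,Y'(\lambda(1-x^2))\,dx=\int_t^\infty\frac{1-p^2}p\,dy.$$
By (2) we also have $J=t+\int_t^\infty(1-p)\,dy$. Subtracting,
$$t=\int_t^\infty(1/p-1)\,dy.\tag{9}$$

Define an even function $g:\mathbb R\to[t,\infty)$ by
$$|u|=\int_t^{g(u)}\frac{dy}{p(y)}.$$
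The integral converges at $t$ because $F'(t)<0$. The function $g$ is $C^1$, increases with $|u|$, and satisfies $F(g)=\lambda(1-g'^2)$. By (9), $0\le g(u)-|u|\le t$, and $g(u)-|u|\to0$ as $|u|\to\infty$. Changing variables gives
$$\int_{\mathbb R}(1-g'^2)\,du=2J,\qquad\int_{\mathbb R}F(g)\,du=2\lambda J,\qquad\int_{\mathbb R}g\,|F'(g)|\,du=4\lambda J.\tag{10}$$
For the last identity, the integral equals $2\int_0^\lambda Y(v)(1-v/\lambda)^{-1/2}dv$.

For a large real number $L$, define
$$\epsilon_r=q(r)\,g(r/L),\qquad U(\omega)=\sum_r\omega(r)\epsilon_r.$$

**Lemma 6.** *Every chain satisfies $a(\omega)\le L\,U(\omega)^2/(4J)$.*

This is a form of Minkowski's mixed area inequality.

*Proof.* Let $x(u)=2X(Lu)/W-1$, a step function that increases from $-1$ to $1$. Integration by parts and $g(u)-|u|\to0$ give
$$\int(1-g'x)\,du=\int g\,dx=2U/W.$$
Also $1-x^2\le2(1-g'x)-(1-g'^2)$, the difference being $(x-g')^2$. By (5) and (10),
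$$a(\omega)=\frac{LW^2}8\int(1-x^2)\,du\le L\Big(\frac{WU}2-\frac{JW^2}4\Big)\le\frac{LU^2}{4J}.\qquad∎$$

### Khintchine's representation

**Lemma 7.** *Let $L$ be large and $S=\lceil2L\log L\rceil$. There is a set $\Omega$ of at least $\exp(6\lambda JL-O(\log L))$ chains that have a common even width $W\ll L$ and a common height $H$. Each has all slopes in $[-S,S]$ and satisfies $a(\omega)\le4\lambda^2JL^3+O(L^2)$.*

*Proof.* Let the $\omega(r)$, $r\in\mathbb Q$, be independent, with
$$\mathbb P(\omega(r)=k)=(1-e^{-\epsilon_r})e^{-k\epsilon_r}\qquad(k\ge0).$$
The functions $f(x)$, $x/(e^x-1)$ and $e^{-x/2}$ are decreasing and decay exponentially. Apply (4) to their compositions with $u\mapsto qg(u/L)$, and sum over $q$. Since $g\ge t$, the errors sum to $O(1)$. By (10),
$$\log\mathcal Z:=\sum_rf(\epsilon_r)=2\lambda JL+O(1),\qquad \mathbb EU=\sum_r\frac{\epsilon_r}{e^{\epsilon_r}-1}=4\lambda JL+O(1),$$
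and $\sum_re^{-\epsilon_r/2}\ll L$. In particular $\omega$ has finite support almost surely, and each configuration has probability $e^{-U(\omega)}/\mathcal Z$.

The second and third moments of $\epsilon_r\omega(r)$ are $O(e^{-\epsilon_r/2})$, so they sum to $O(L)$. The integer slopes with $|r|\le L$ have $t\le\epsilon_r\le t+1$, so they contribute $\gg L$ to the variance. Thus $\operatorname{Var}U\asymp L$. By the Berry–Esseen theorem, the distribution function of the standardized $U$ is within $O(L^{-1/2})$ of the normal one. For a sufficiently large constant $K$ and all large $L$, it follows that
$$\mathbb P(|U-\mathbb EU|\le K)\ge2L^{-1/2}.$$

Since $\epsilon_r\ge q(r)|r|/L$, the probability that a slope outside $[-S,S]$ occurs is at most
$$\sum_{q\ge1}\ \sum_{|k|>qS}e^{-|k|/L}\ll1/L.$$
Hence the number of chains with slopes in $[-S,S]$ and $|U-\mathbb EU|\le K$ is at least
$$e^{\mathbb EU-K}\cdot\mathcal Z\cdot L^{-1/2}=\exp(6\lambda JL-O(\log L)).$$

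These chains have $W\le U/t\ll L$ and $|H|\le SW$. Keeping only the most frequent pair $(W,H)$ loses a factor $L^{O(1)}$. If $W$ is odd, increase $\omega(0)$ by one in every chain, which changes $U$ by $t$. Lemma 6 gives the area bound. ∎

### Polygons of size exactly $n$

Let $K_1$ be a large constant, and define $L$ by
$$8\lambda^2JL^3=n-K_1n^{2/3}\log n.$$
Since $\lambda J^2=\Psi_*^2$, we have $12\lambda JL=cn^{1/3}+O(\log n)$. Therefore
$$\log|\Omega|\ge\tfrac c2n^{1/3}-O(\log n).\tag{11}$$

We glue two chains and then correct the size, in the spirit of [7, 15]. Take $\omega,\omega'\in\Omega$, numbers $\nu,\nu'\in\{0,1\}$, and integers $b,h,h'$ with
$$(b+1)/2\le h,h'\le b-2S.\tag{12}$$
Let $\iota(z)=(W,H+b)-z$. Place both chains so that they run from $(0,0)$ to $(W,H)$, and take the region between $\omega$ and $\iota(\omega')$. On its left, attach the cap with corners
$$(0,0),\ (-1,S),\ (-2,2S),\ (-2,2S+\nu),\ (-1,S+h),\ (0,b).$$
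On its right, attach the image under $\iota$ of the cap with parameters $h',\nu'$.

The lower slopes of the left cap equal $-S$. By (12), its upper slopes satisfy $h-S-\nu\ge b-S-h\ge S$. The right cap is analogous, so the union is a convex lattice polygon. Counting column by column, its size is
$$\alpha+(W+1)b+h+h'+\chi(\nu+\nu').\tag{13}$$
Here $\chi=\frac12,1,0$ for area, lattice points and interior points respectively, and $\alpha$ depends only on $\omega,\omega'$. By Pick's formula, $\alpha=a(\omega)+a(\omega')+O(W)$.

Put $D=n-\alpha$, so that $D\ge K_1n^{2/3}\log n-O(L^2)$. Choose $b\equiv H\pmod2$ within distance $1$ of $D/(W+\frac52)$. If $K_1$ is large enough, then $b\ge20S$ for all large $n$. Moreover,
$$D-(W+1)b=\tfrac32b+O(W).$$
So we can choose $h,h'=\frac34b+O(W)$ and $\nu,\nu'$ to make (13) equal to $n$. Since $W=o(b)$, condition (12) holds.

Different pairs $(\omega,\omega')$ give different polygons, and all of them lie in one square of side $n^{O(1)}$. An affine map is determined by the images of three non-collinear points. So each class contains at most $n^{O(1)}$ of these polygons, and
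$$N(n)\ge|\Omega|^2n^{-O(1)}.$$

For the symmetric count take $\omega'=\omega$, $h'=h$ and $\nu'=\nu$. The centre $(W/2,(H+b)/2)$ is a lattice point. Varying $h$ and $\nu$ now changes the area in steps of $1$ and the other sizes in steps of $2$, so every permitted $n$ is reached. Thus $N^{\rm s}(n)\ge|\Omega|n^{-O(1)}$.

Together with (11) and Section 4, this proves Theorem 1. ∎

**Proof of Theorem 3.** Choose $\lambda_0\in(0,\lambda_1)$ with $\Psi\le\theta\Psi_*$ on $(0,\lambda_0]$. By (8) and Theorem 1, the classes with $\beta W^2/8\notin[\lambda_0,\lambda_1]$ form a fraction at most
$$\exp\Big(-\big(\tfrac23c(1-\theta)-o(1)\big)n^{1/3}\Big).$$
Since $\beta\asymp n^{-2/3}$, all other classes have $W\asymp n^{1/3}$. ∎

## 6. The numerical value

To finish Theorem 2, we prove that $\Psi_*\le(1+\eta)\Psi_\infty$ with $\eta=1.9\cdot10^{-4}$. Theorems 1 and 3 do not depend on this section.

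### Step 1: a contour estimate

Write $s=\sigma+i\tau$. Let $\mathcal C_1$ be the segment $\sigma=-\frac32$, $|\tau|\le10$. Let $\mathcal C_2$ consist of the two segments $|\sigma|\le\frac32$, $\tau=\pm10$, and the two rays $\sigma=\frac32$, $|\tau|\ge10$.

The functional equation gives
$$M(s)=-(2\pi)^s\,\frac{s-1}{2s}\,\frac{\cos(\pi s/2)}{\sin^2(\pi s/2)}\,\frac{\zeta(-s)\zeta(2-s)}{\zeta(1-s)}.$$
The last factor is a Dirichlet series in $-s$ with positive coefficients. On $\mathcal C_1$ its modulus is therefore at most $\zeta(\frac32)\zeta(\frac72)/\zeta(\frac52)<2.2$. The trigonometric factor has modulus $\sqrt{2/\cosh\pi\tau}$ there. Hence
$$|sM(s)|\le0.14\,|s-1|\,e^{-\pi|\tau|/2}\quad\text{on }\mathcal C_1.$$
Cauchy–Schwarz and $|s-1|/|s|\le\frac53$ give, respectively,
$$\frac1{2\pi}\int_{\mathcal C_1}|sM|\,|ds|<0.076,\qquad\frac1{2\pi}\int_{\mathcal C_1}|M|\,|ds|<0.048.\tag{14}$$

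On the ray $\sigma=\frac32$, $\tau\ge10$, we have $|\Gamma(s)|\le2.51\,\tau e^{-\pi\tau/2}$ and
$$|\zeta(s+1)/\zeta(s)|\le\zeta(\tfrac52)\zeta(\tfrac32)/\zeta(3)<2.92.$$
Hiary, Patel and Yang [14] proved that $|\zeta(\frac12+i\tau)|\le0.618\,\tau^{1/6}\log\tau$ for $\tau\ge3$. This is at most $0.21\tau$ for $\tau\ge10$. So $|M(s)|\le1.54\,\tau^2e^{-\pi\tau/2}$ on the ray.

Next we show that $|M(\sigma+10i)|$ increases on $[-\frac32,\frac32]$. We use the classical facts that the ordinates $\gamma$ of the nontrivial zeros satisfy $|\gamma|>14.1$ and $\sum_{\gamma>0}\gamma^{-2}<0.0233$. They imply $\sum_\rho(10-\gamma)^{-2}<0.29$. By [11, Chapter 12],
$$\Re\frac{\zeta'}\zeta(s)=\sum_\rho\Re\frac1{s-\rho}-\Big[\Re\Big(\frac1{s-1}+\frac12\frac{\Gamma'}\Gamma\big(\tfrac s2+1\big)\Big)-\frac12\log\pi\Big].$$
For $\tau=10$ and $|\sigma|\le\frac52$, the sum lies between $0.29\min(\sigma-1,0)$ and $0.29\max(\sigma,0)$. By Stirling's formula, the bracket lies in $[0.15,0.33]$ and $\Re(\Gamma'/\Gamma)(s)>2.25$. So for $|\sigma|\le\frac32$,
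$$\partial_\sigma\log|M(\sigma+10i)|\ge2.25+0.29(\sigma-|\sigma|-2)-0.66+0.15>0.$$

It follows that $|M|<2.33\cdot10^{-5}$ on the horizontal segments. The integral of $|sM|$ is less than $7.1\cdot10^{-4}$ on each segment and less than $1.9\cdot10^{-4}$ on each ray. Therefore
$$\frac1{2\pi}\int_{\mathcal C_2}|sM|\,|ds|<3\cdot10^{-4},\qquad\frac1{2\pi}\int_{\mathcal C_2}|M|\,|ds|<3\cdot10^{-5}.\tag{15}$$

### Step 2: consequences for $F$

Put
$$G(y)=F(y)-\kappa y^{-2},\qquad T(y)=G(y)+\frac1y\int_y^\infty G,\qquad w(y)=y^2F(y).$$
By Mellin inversion, $G$, $yG'$ and $T$ are the integrals of $M(s)y^{-s}/(2\pi i)$ over $\sigma=\frac32$, with multipliers $1$, $-s$ and $s/(s-1)$ respectively.

Move the contour to $\mathcal C_1\cup\mathcal C_2$. The only pole crossed is $s=0$, where
$$M(s)=\frac1{6s^2}+\frac{C_1}s+O(1),\qquad C_1=-2\zeta'(-1)-\tfrac16\log2\pi=0.0245\ldots.$$
With $m(y)=\max(y^{3/2},y^{-3/2})$, the bounds (14) and (15) give
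$$\big|G(y)-\tfrac16\log\tfrac1y-C_1\big|\le0.048\,y^{3/2}+3\cdot10^{-5}m(y),\tag{16}$$
$$\big|yG'(y)+\tfrac16\big|,\ \big|T(y)+\tfrac16\big|\le0.076\,y^{3/2}+3\cdot10^{-4}m(y).\tag{17}$$

Let $y_1=0.02$. On $[y_1,\frac32]$ the right side of (17) is convex, and it is below $0.141$ at both endpoints. In (16), use $y\log\frac1y\le1/e$ for $y\le\frac12$ and $y\log\frac1y\le1-y$ for $y\ge\frac12$. We obtain
$$yG'<-0.025,\qquad T<-0.025,\qquad yG<0.105\qquad\text{on }[y_1,\tfrac32].\tag{18}$$
Estimate (16) also gives $G(y_1)>0$, and $y^2G(y)<2.76\cdot10^{-4}$ for $y\le y_1$. Since $w=\kappa+y^2G$,
$$\sqrt{w(y)}\le(1+\eta)\sqrt\kappa\qquad(0<y\le y_1).\tag{19}$$

### Step 3: a monotonicity property

Define
$$R(y)=F(y)\big(\sqrt{w(y)}-\sqrt\kappa\big)=G(y)\,\Theta(w(y)),\qquad\Theta(w)=\frac w{\sqrt w+\sqrt\kappa}.$$
We claim that $R'(y)<0$ whenever $y\ge y_1$ and $R(y)>0$.

Suppose first that $y\le\frac32$. For $w\ge\kappa$ we have $0<\Theta'/\Theta\le3/(4\kappa)$. So (18) gives
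$$\frac{yR'}{\Theta(w)}\le yG'+\frac3{2\kappa}(yG)^2<-0.025+0.023<0.$$

For $y\ge\frac32$ it suffices to show that
$$-w'(y)/y=\sum_k\Lambda_k(ky-2)e^{-ky}>0.$$
This is clear for $y\ge2$. On $[\frac32,2]$ only the first term can be negative. The first three terms, multiplied by $e^y$, sum to
$$y-2+3(y-1)e^{-y}+\tfrac73(3y-2)e^{-2y}.$$
This function increases on $[\frac32,2]$ and exceeds $0.12$ at $\frac32$. The claim follows, so $R_+$ is nonincreasing on $[y_1,\infty)$.

### Step 4: conclusion

Let $u_1=F(y_1)$ and $Q(u)=R(Y(\min(u,u_1)))$. Then $Q_+$ is nondecreasing and $Q(u_1)>0$. For $u\le u_1$ we have
$$Y(u)=\sqrt{\kappa/u}+Q(u)u^{-3/2}.$$
For $u\ge u_1$, (19) gives $Y(u)\le(1+\eta)\sqrt{\kappa/u}$. Hence, for every $\lambda>0$,
$$\Psi(\lambda)\le(1+\eta)\Psi_\infty+\frac{I}{2\sqrt\lambda},\qquad I=\int_0^\lambda\frac{Q(u)u^{-3/2}}{\sqrt{1-u/\lambda}}\,du.$$
It remains to show that $I\le0$. If $Q(\lambda)\le0$, then $Q\le0$ on $(0,\lambda]$ and we are done.

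Otherwise $Q(u)\le Q(\lambda)$ for $u<\lambda$, and $Q(u)\ge Q(\lambda)$ for $u>\lambda$. Consider the kernel
$$k(u)=u^{-3/2}\big(\mathbf 1_{u<\lambda}(1-u/\lambda)^{-1/2}-1\big).$$
It is positive for $u<\lambda$ and negative for $u>\lambda$. Its integral is zero, since
$$\int_x^\infty k=2x^{-1/2}\big(\sqrt{1-x/\lambda}-1\big)\to0\qquad(x\to0).$$
Thus $\int kQ=\int k\,(Q-Q(\lambda))\le0$. Writing $w_1=w(y_1)$ and using $\int_0^{u_1}Y=y_1u_1+\int_{y_1}^\infty F$, we get
$$I\le\int_0^\infty Q(u)u^{-3/2}du=\int_{y_1}^\infty G+\frac{3w_1+\kappa-4\sqrt{\kappa w_1}}{y_1}=y_1T(y_1)+\frac{2(\sqrt{w_1}-\sqrt\kappa)^2}{y_1}.$$
By (18) and (19), this is less than $-5\cdot10^{-4}+3\cdot10^{-6}<0$. Theorem 2 follows. ∎
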